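\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}{Conjecture}

\newcommand{\sbool}{\{-1,1\}}
\newcommand{\ent}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\Inf}{\mathsf{Inf}}
\newcommand{\Var}{\mathsf{Var}}
\newcommand{\size}{\mathsf L}
\newcommand{\IP}{\mathsf{IP}}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}

\title{Optimal Fourier Entropy Bounds for De Morgan Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Fourier Entropy-Influence Conjecture predicts that a function $f$ computed by a De Morgan formula with $L$ leaves satisfies
\[
\ent(\wh f^{\,2})=O(\sqrt L).
\]
We prove this for all formulas, with no assumption on depth, balance, or how often a variable is read. We also prove the formula analogue of Mansour's conjecture: all but $\eps$ of the Fourier weight lies on $2^{O(\sqrt L\log(1/\eps))}$ coefficients. Both follow from a bound on the approximate spectral norm,
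\[
\|\wh f\|_{1,1/3}\le 2^{O(\sqrt L)}.
\]
The dependence on $L$ is optimal, and removes a factor $\log L$ from the exponent given by quantum query algorithms. The proof constructs, for every formula, a quantum walk on a graph of bounded degree that evaluates it in $O(\sqrt L)$ steps.

The construction has consequences outside Fourier analysis. The bipartite formula size of inner product on $m$ bits is $\Theta(m^2)$. An explicit function needs De Morgan formulas of size $\Omega(n^3/(\log n\log\log n))$, which improves Tal's bound by a factor $\log\log n$. Every bipartite formula with $L$ leaves can be evaluated with $O(\sqrt L)$ qubits of communication.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The squared Fourier coefficients of a function $f\colon\sbool^n\to\sbool$ sum to one. The entropy of this distribution, and the mean size of a set drawn from it, are the \emph{Fourier entropy} and the \emph{total influence} of $f$:
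\[
\ent(\wh f^{\,2})=\sum_{S\subseteq[n]}\wh f(S)^2\log\frac1{\wh f(S)^2},
\qquad
\Inf(f)=\sum_{S\subseteq[n]}|S|\,\wh f(S)^2 .
\]
Logarithms are binary. Friedgut and Kalai proposed that the second quantity controls the first.

\begin{conj}[Fourier Entropy-Influence Conjecture, FEIC \cite{FK96}]
\label{conj:fei}
$\ent(\wh f^{\,2})=O(\Inf(f))$ for all Boolean $f$.
\end{conj}

Much of the interest in FEIC comes from what it says about models of computation. If a model computes only functions of influence at most $I$, then FEIC makes these functions close to polynomials with $2^{O(I)}$ terms. For DNFs, at fixed accuracy, this prediction was made independently by Mansour.

\begin{conj}[Mansour's conjecture \cite{Man95}]
\label{conj:mansour}
For $t\ge2$ and $0<\eps\le1/2$, a $t$-term DNF has all but $\eps$ of its Fourier weight on $t^{O(\log(1/\eps))}$ coefficients.
\end{conj}

The other classical model with a sharp influence bound is that of De Morgan formulas. Khrapchenko's theorem \cite{Khr71} says that a formula with $L$ leaves satisfies $\Inf(f)\le\sqrt{L\cdot\Var(f)}$. So FEIC predicts
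\begin{equation}
\label{eq:prediction}
\ent(\wh f^{\,2})=O\bigl(\sqrt{L\cdot\Var(f)}\bigr),
\end{equation}
and concentration on $2^{O(\sqrt L)}$ coefficients. In both models the known bounds miss the prediction by the logarithm of the influence bound. The number of coefficients is $t^{O(\log\log t)}$ for DNFs \cite{Man95} and $2^{O(\sqrt L\log L)}$ for formulas.

Paraashar and Saurabh \cite{PS26} recently proved that $\ent(\wh f^{\,2})=O(\log(1+\|\wh f\|_{1,1/3}))$, where $\|\wh f\|_{1,1/3}$ is the smallest spectral norm of a polynomial within $1/3$ of $f$ at every point. Formulas have such approximants of degree $O(\sqrt L)$ \cite{Rei11a}. Low degree alone does not suffice, because for some functions $\log\|\wh f\|_{1,1/3}$ exceeds the approximate degree by a logarithmic factor \cite{CCMP20}. The question is whether this loss occurs for formulas.

\subsection{Our results}

We show that it does not, and so we prove \eqref{eq:prediction}. We do not prove Conjecture~\ref{conj:fei} or Conjecture~\ref{conj:mansour}, and we obtain no improvement on Mansour's bound for DNFs.

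\paragraph{Approximate spectral norm.}
Our main result is Theorem~\ref{thm:norm}. If $f$ has a formula with $L$ leaves and $0<\eps\le1/2$, then there is a polynomial $P$ with
\begin{equation}
\label{eq:intro-norm}
\|f-P\|_\infty\le\eps,\qquad
\deg P=O\bigl(\sqrt L\log\tfrac1\eps\bigr),\qquad
\|\wh P\|_1\le2^{O(\sqrt L\log(1/\eps))}.
\end{equation}
The norm bound still holds if the leaves are arbitrary parities.

\paragraph{Entropy and concentration.}
Theorem~\ref{thm:entropy} gives
\[
\ent(\wh f^{\,2})=O\Bigl(\sqrt L\cdot\Var(f)\log\frac2{\Var(f)}\Bigr),
\]
which implies \eqref{eq:prediction}. It also places all but $\eps$ of the Fourier weight on $2^{O(\sqrt L\log(1/\eps))}$ coefficients. The inner product function shows that $\sqrt L$ cannot be lowered in either statement. In particular, FEIC holds for every formula that meets Khrapchenko's bound up to a fixed constant. By \eqref{eq:intro-norm} and the algorithm of Gopalan, Kalai and Klivans \cite{GKK08}, formulas are agnostically learnable with membership queries under the uniform distribution in time $\mathrm{poly}(n)\,2^{O(\sqrt L)}$, for any fixed accuracy.

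\paragraph{Formula lower bounds.}
In a \emph{bipartite formula}, each leaf is an arbitrary function of Alice's input or of Bob's input. Theorem~\ref{thm:bipartite} shows that inner product on $m$ bits has bipartite formula size $\Theta(m^2)$. Theorem~\ref{thm:tradeoff} shows that a function having correlation at most $2^{-r}$ with all formulas of size $s\ge r$ needs formulas of size $\Omega(rs)$. From this we deduce, in Theorem~\ref{thm:explicit}, a lower bound of
\[
\Omega\Bigl(\frac{n^3}{\log n\,\log\log n}\Bigr)
\]
on the De Morgan formula size of a polynomial-time computable function.

\paragraph{Quantum communication complexity.}
Theorem~\ref{thm:qcc} evaluates any bipartite formula with $L$ leaves using $O(\sqrt L)$ qubits of communication and no prior entanglement. This extends the optimal protocol for disjointness \cite{AA05} from one formula to all formulas.

\paragraph{Main ingredients.}
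Suppose that a quantum walk reads one input bit at a time and moves to one of $O(1)$ neighbors at each step. After $T$ steps its amplitudes are sums over $2^{O(T)}$ paths, and each path contributes one monomial. So it is enough to evaluate a formula by such a walk in $O(\sqrt L)$ steps. The formula tree cannot serve as the graph, since its depth may be linear in $L$. Rebalancing the formula does not work either, since the standard constructions increase its size by more than a constant factor.

We instead contract the formula repeatedly, and keep all the intermediate formulas $F_0,F_1,F_2,\dots$, of sizes at most $L,L/4,L/16,\dots$. The walk moves on the union of their leaf sets. Consecutive formulas are joined by blocks of bounded size. Inside each block, the number of points in which a minterm meets a maxterm is preserved, and this is the only consistency that the walk needs. Each $F_j$ can therefore be weighted on its own, at cost $\sqrt{L/4^j}$. The costs add over the levels, so no constant factor is compounded.

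\subsection{Prior work}

FEIC is known for symmetric functions and read-once decision trees \cite{OWZ11}, and for read-once formulas \cite{CKLS16,OT13}. Shmalo proved it for linear threshold functions and read-$k$ unions of them \cite{Shm26a}, and for planar percolation crossings \cite{Shm26b}. For general functions, Kelman, Kindler, Lifshitz, Minzer and Safra \cite{KKLMS20} come within a logarithmic factor. Fourier entropy has also been bounded by average decision-tree depth \cite{CKLS16}, by unambiguous certificate complexity \cite{ACKSW21}, and by randomized query complexity and average conical junta degree \cite{PS26}.

Quantum formula evaluation began with the algorithm of Farhi, Goldstone and Gutmann for the balanced NAND tree \cite{FGG08}. Ambainis, Childs, Reichardt, \v Spalek and Zhang \cite{ACRSZ10} gave a walk on the formula tree that takes $O(\sqrt L)$ steps for approximately balanced formulas, and $L^{1/2+o(1)}$ steps in general. Reichardt gave a time-efficient algorithm with $O(\sqrt L\log L)$ queries \cite{Rei11b}, and an algorithm with $O(\sqrt L)$ queries \cite{Rei11a}. The latter uses a reflection that is not local. Tal \cite{Tal17} turned its degree bound into formula lower bounds, and his method was developed further in \cite{Bog18,KKLMO20}.

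The standard simulation of quantum queries by communication loses a logarithmic factor \cite{BCW98}. Aaronson and Ambainis \cite{AA05} removed it for disjointness by using a local search algorithm. With prior entanglement it can be removed for all symmetric functions \cite{CCHMPW22}, but it cannot be removed in general \cite{CCMP20}.

\subsection{Comparison with previous work}

Reichardt's algorithm gives an approximant of degree $O(\sqrt L)$ in the $L$ leaf variables. Counting its monomials gives spectral norm $2^{O(\sqrt L\log L)}$, and hence entropy $O(\sqrt L\log L)$. The results of \cite{CKLS16,OT13} do not apply, since identifying variables in a read-once formula changes the input distribution. For approximately balanced formulas, our path count could be applied to the walk of \cite{ACRSZ10}. The new step is a walk that is both local and optimal for \emph{every} formula. This generality is needed for lower bounds.

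Tal \c ite{}%
proved the bounds $\Omega(m^2/\log^2m)$ for bipartite formulas and $\Omega(n^3/(\log n(\log\log n)^2))$ for an explicit function \cite{Tal17}; see also \cite{Bog18}. These are the best earlier bounds that we know of. Section~\ref{sec:lower} follows the arguments of those two papers, with \eqref{eq:intro-norm} in place of monomial counting.

Several of our tools are standard. The decomposition in Lemma~\ref{lem:contract} comes from parallel tree contraction \cite{GMT88}, and similar ones are used for formulas in \cite{IMZ19,Tal14}. The weights of Lemma~\ref{lem:weights}, and the analysis of two reflections by positive and negative witnesses, come from the theory of span programs \cite{Rei11a,JK17}. Passing from increasingly accurate approximants to entropy is the method of \cite{PS26}.

\paragraph{Organization.}
Section~\ref{sec:prelims} fixes notation. Section~\ref{sec:walk} builds the walk (Theorem~\ref{thm:walk}). Section~\ref{sec:entropy} derives the bounds on spectral norm and entropy (Theorems~\ref{thm:norm} and~\ref{thm:entropy}). Section~\ref{sec:lower} proves the formula lower bounds, and Section~\ref{sec:qcc} gives the communication protocol.

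\section{Preliminaries}
\label{sec:prelims}

Every $g\colon\sbool^n\to\mathbb R$ has a unique expansion $g=\sum_S\wh g(S)\prod_{i\in S}x_i$. Expectations, inner products and $\|g\|_2$ refer to the uniform measure. The \emph{spectral norm} is $\|\wh g\|_1=\sum_S|\wh g(S)|$. It is subadditive and submultiplicative, and it does not increase when variables are replaced by signed parities. For Boolean $f$ we have $\Var(f)=1-\wh f(\emptyset)^2$.

\paragraph{Formulas.}
A \emph{formula} is a rooted binary tree with gates $\wedge$ and $\vee$, whose leaves are literals or constants. Its \emph{size} is its number of leaves, and $\size(f)$ is the least size of a formula for $f$. We encode true by $-1$ and false by $1$. Giving each leaf $e$ its own variable $z_e$ produces a monotone read-once formula, which we call a \emph{skeleton}. We write $E(F)$ for the leaf set of a skeleton $F$, and $|F|$ for its size.

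\paragraph{Minterms and maxterms.}
These are subsets of $E(F)$, defined recursively. A leaf $e$ has $\{e\}$ as its only minterm and maxterm. A minterm of $G\vee H$ is a minterm of $G$ or of $H$. A minterm of $G\wedge H$ is the union of a minterm of $G$ and a minterm of $H$. For maxterms, exchange $\wedge$ and $\vee$. The following facts are immediate by induction.

\begin{lemma}
\label{lem:terms}
Let $F$ be a skeleton.
\begin{enumerate}[label=(\alph*),nosep]
\item If $F(z)$ is true, some minterm consists of true leaves. If $F(z)$ is false, some maxterm consists of false leaves.
\item Every minterm meets every maxterm in exactly one leaf.
\item Let $H$ be a subformula and $P$ a minterm of $F$. Then $P\cap E(H)$ is empty or a minterm of $H$. Suppose that $H$ is replaced by another skeleton $H'$. In the first case $P$ remains a minterm. In the second, replacing $P\cap E(H)$ by any minterm of $H'$ gives a minterm. The same holds for maxterms.
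\end{enumerate}
\end{lemma}

\begin{lemma}
\label{lem:weights}
Every skeleton $F$ has leaf weights $r_e>0$ such that, for every minterm $P$ and maxterm $Q$,
\[
\sum_{e\in P}r_e\le\sqrt{|F|}
\qquad\text{and}\qquad
\sum_{e\in Q}\frac1{r_e}\le\sqrt{|F|}.
\]
\end{lemma}
\begin{proof}
For a single leaf take $r_e=1$. If $F=G_1\wedge G_2$, multiply the weights of $G_i$ by $\sqrt{|G_i|/|F|}$. A minterm then costs at most $(|G_1|+|G_2|)/\sqrt{|F|}=\sqrt{|F|}$. A maxterm lies in one $G_i$, and costs at most $\sqrt{|G_i|}\sqrt{|F|/|G_i|}=\sqrt{|F|}$. If $F=G_1\vee G_2$, divide by the same factors.
\end{proof}

\paragraph{Shrinkage.}
A $p$-random restriction $\rho$ leaves each variable free with probability $p$, and otherwise fixes it uniformly, independently for all variables. The following result is used only in Theorem~\ref{thm:explicit}.

\begin{theorem}[\cite{Has98,Tal14}]
\label{thm:shrink}
For every Boolean $g$ and $0<p\le1$, we have $\E_\rho\,\size(g|_\rho)=O(p^2\size(g)+1)$.
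\end{theorem}

\section{Local Walks}
\label{sec:walk}

We first describe one contraction step. Part~(ii) of the next lemma is used to build the walk, and part~(i) is used in Section~\ref{sec:lower}.

\begin{lemma}
\label{lem:contract}
Let $F$ be a skeleton and $m\ge1$ an integer. There is a skeleton $F'$ on new leaves, with $|F'|\le\max\{1,6|F|/m\}$, and there are partitions $E(F)=\bigsqcup_kB_k$ and $E(F')=\bigsqcup_kB'_k$ with $|B_k|\le m$ and $|B'_k|\le2$, such that the following hold.
\begin{enumerate}[label=(\roman*),nosep]
\item $F$ is equivalent to $F'$ with its leaves replaced by formulas of size at most $m$.
\item There are maps $P\mapsto P'$ from minterms of $F$ to minterms of $F'$, and $Q\mapsto Q'$ from maxterms of $F$ to maxterms of $F'$, such that
\begin{equation}
\label{eq:block}
|P\cap Q\cap B_k|=|P'\cap Q'\cap B'_k|\qquad\text{for all }P,Q,k.
\end{equation}
\end{enumerate}
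\end{lemma}

\begin{proof}
Let $|v|$ be the number of leaves below a node $v$, and put $\phi(v)=\lceil|v|/m\rceil$. Call a gate \emph{critical} if its value of $\phi$ exceeds that of both children. A critical gate has $\phi\ge2$. A noncritical gate has a child with the same $\phi$. Its other child then has fewer than $m$ leaves, and so contains no critical gate.

\emph{Counting critical gates.} We claim that the number $c(v)$ of critical gates in the subformula at $v$ is at most $\max\{0,2\phi(v)-3\}$. This is clear for leaves, and passes to noncritical gates by the last remark. Let $v$ be critical, and let its children have values $\phi_1\ge\phi_2$. Then $\phi(v)\ge\phi_1+1$ and $\phi(v)\ge\phi_1+\phi_2-1$. By induction,
\[
c(v)\le
\begin{cases}
1&\text{if }\phi_1=1,\\
2\phi_1-2&\text{if }\phi_1\ge2\text{ and }\phi_2=1,\\
2\phi_1+2\phi_2-5&\text{if }\phi_2\ge2.
\end{cases}
\]
Each of these is at most $2\phi(v)-3$. So if $|F|>m$, the total number $c$ of critical gates is less than $2|F|/m-1$.

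\emph{The pieces.} Let $v$ be the root or a child of a critical gate. If $\phi(v)=1$, the subformula at $v$ is a piece. It has at most $m$ leaves, and we replace it by a new leaf.

If $\phi(v)\ge2$, descend from $v$ through children with the same $\phi$ until a critical gate $w$ is reached. If $w\ne v$, write the subformula at $v$ as $C[G]$, where $G$ is the subformula at $w$. The context $C[\cdot]$ is a piece, and it has $|v|-|w|<m$ leaves. We replace
\[
C[G]\quad\text{by}\quad a\vee(b\wedge G),
\]
where $a$ and $b$ are new leaves.

Every leaf of $F$ lies in exactly one piece. Let $B_k$ be the leaves of the $k$th piece, and $B'_k$ the leaves that replace them. There are $c+1$ subformula pieces and at most $c$ contexts, so $|F'|\le3c+1$. This is $1$ if $|F|\le m$, and is less than $6|F|/m$ otherwise. By monotonicity $C[G]=C[\mathrm{false}]\vee(C[\mathrm{true}]\wedge G)$, which proves~(i).

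\emph{Minterms and maxterms.} Make the replacements one at a time. Consider one of them, at a node $v$, which replaces the leaves $B$ by $B'$. A minterm or maxterm with no leaf below $v$ is left unchanged. For the others we change only the part in $B$. For a subformula piece, this part becomes the new leaf. For a context:
\begin{itemize}[nosep]
\item in a minterm it becomes $\{b\}$ if the minterm meets $E(G)$, and $\{a\}$ otherwise;
\item in a maxterm it becomes $\{a\}$ if the maxterm meets $E(G)$, and $\{a,b\}$ otherwise.
\end{itemize}
By Lemma~\ref{lem:terms}(c), minterms go to minterms and maxterms go to maxterms. By Lemma~\ref{lem:terms}(b), a minterm and a maxterm meet exactly once both before and after the replacement. Nothing changes outside $B$ and $B'$. Hence they meet as often in $B'$ afterwards as they did in $B$ before. The other replacements do not affect membership in $B$ or in $B'$, so \eqref{eq:block} follows.
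\end{proof}

We now join the successive contractions into a single walk.

\begin{theorem}
\label{thm:walk}
Let $F$ be a skeleton of size $L$, and put $T=\lceil42\sqrt L\rceil$. There are a finite set $\Omega$, an element $o\in\Omega$, and real orthogonal $\Omega\times\Omega$ matrices $R(z),R'(z)$ with the following properties.
\begin{enumerate}[label=(\roman*),nosep]
\item Each matrix is block diagonal for its own partition of $\Omega$. The partitions do not depend on $z$, and all blocks have size at most $26$. Every block is either a constant matrix or a $1\times1$ matrix $(-z_e)$. Only one of $R,R'$ depends on $z$.
\item Put $U=RR'$ and
\[
p(z)=\frac1T\sum_{t=0}^{T-1}\bigl(U(z)^t\bigr)_{oo}.
\]
Then $5/6\le p(z)\le1$ if $F(z)$ is true, and $|p(z)|\le1/6$ if $F(z)$ is false.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $F_0=F$, and obtain $F_{j+1}$ from $F_j$ by Lemma~\ref{lem:contract} with $m=24$. Stop at the first $h\ge1$ with $|F_h|=1$. Then $|F_j|\le L/4^j$ for $j<h$, so
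\begin{equation}
\label{eq:sum}
\sum_{j<h}\sqrt{|F_j|}\le2\sqrt L .
\end{equation}
Write $E_j=E(F_j)$. Let $\Omega$ be the disjoint union of $E_0,\dots,E_h$, and let $o$ be the only element of $E_h$. For $j<h$, give $E_j$ the weights of Lemma~\ref{lem:weights} for $F_j$. Put $r_o=22\sqrt L$.

\emph{Witness vectors.} Iterating the maps of Lemma~\ref{lem:contract}(ii), a minterm $P$ of $F$ gives minterms $P_0=P,P_1,\dots,P_h=\{o\}$ of the formulas $F_j$. A maxterm $Q$ gives $Q_0,\dots,Q_h$ in the same way. With $\delta_e$ the standard basis of the Euclidean space $\mathbb R^\Omega$, define
\[
u_P=\sum_{j=0}^h\sum_{e\in P_j}r_e^{1/2}\,\delta_e,
\qquad
v_Q=\sum_{j=0}^h(-1)^{h-j}\sum_{e\in Q_j}r_e^{-1/2}\,\delta_e .
\]
Lemma~\ref{lem:weights} and \eqref{eq:sum} give
\begin{equation}
\label{eq:norms}
\|u_P\|^2\le r_o+2\sqrt L,
\qquad
\|v_Q\|^2\le r_o^{-1}+2\sqrt L .
\end{equation}

\emph{The reflections.} Fix $0\le j<h$, and a pair of corresponding parts $B\subseteq E_j$ and $B'\subseteq E_{j+1}$ from Lemma~\ref{lem:contract}. The set $B\cup B'$ has at most $26$ elements. On it, the restrictions of $u_P$ and $v_Q$ have inner product
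\[
(-1)^{h-j}\bigl(|P_j\cap Q_j\cap B|-|P_{j+1}\cap Q_{j+1}\cap B'|\bigr)=0,
\]
for all $P$ and $Q$, by \eqref{eq:block}. Let $\Pi$ be the orthogonal projection of $\mathbb R^{B\cup B'}$ onto the span of the restrictions of all the $u_P$. The reflection $2\Pi-I$ fixes the restriction of every $u_P$, and negates the restriction of every $v_Q$. Let $R_j$ be the direct sum of these reflections over all pairs $(B,B')$. It acts on the coordinates $E_j\cup E_{j+1}$.

In addition, let $R_{-1}$ be the diagonal matrix on $E_0$ with entries $-z_e$, and let $R_h=(1)$ act on $E_h$. Define
\[
R=\bigoplus_{\substack{-1\le j\le h\\ j\equiv h\ (\mathrm{mod}\ 2)}}R_j,
\qquad
R'=\bigoplus_{\substack{-1\le j\le h\\ j\not\equiv h\ (\mathrm{mod}\ 2)}}R_j .
\]
The set $E_j$ is acted on by $R_{j-1}$ and $R_j$ only. So each direct sum covers every coordinate once, and (i) holds. Put $A=\frac1T\sum_{t<T}U^t$. Then $\|A\|\le1$ and $p=\langle\delta_o,A\delta_o\rangle$.

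\emph{True inputs.} Choose a minterm $P$ consisting of true leaves, and put $u=u_P$. Since $-z_e=1$ on $P$, every $R_j$ fixes the restriction of $u$. Hence $Uu=u$, and both $A$ and its transpose fix $u$. Write $\delta_o=\alpha+\beta$, with $\alpha$ parallel to $u$ and $\beta$ orthogonal to $u$. By \eqref{eq:norms},
\[
\|\alpha\|^2=\frac{r_o}{\|u\|^2}\ge\frac{11}{12}.
\]
Therefore $p=\|\alpha\|^2+\langle\beta,A\beta\rangle\ge\|\alpha\|^2-\|\beta\|^2\ge5/6$.

\emph{False inputs.} Choose a maxterm $Q$ consisting of false leaves, and put $v=v_Q$. Every $R_j$ other than $R_h$ negates the restriction of $v$. Thus $R'v=-v$ and $Rv=-v+2r_o^{-1/2}\delta_o$. It follows that
\[
\delta_o=\tfrac12r_o^{1/2}(v-Uv).
\]
The sum defining $A\delta_o$ now telescopes, and \eqref{eq:norms} gives
\[
|p|\le\|A\delta_o\|\le\frac{r_o^{1/2}\|v\|}{T}\le\frac{\sqrt{1+44L}}{T}\le\frac16 .\qedhere
\]
\end{proof}

\section{Spectral Norm and Entropy}
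\label{sec:entropy}

Counting the paths of the walk gives our main theorem.

\begin{theorem}
\label{thm:norm}
There is an absolute constant $C$ with the following property. If $f$ is computed by a formula of size $L$ and $0<\eps\le1/2$, then there is a polynomial $P$ with $\|f-P\|_\infty\le\eps$ and
\[
\deg P\le C\sqrt L\log\frac1\eps,
\qquad
\log\|\wh P\|_1\le C\sqrt L\log\frac1\eps .
\]
Apart from the degree bound, this remains true if the leaves are signed parities.
\end{theorem}

\begin{proof}
Substituting for the leaves does not increase the spectral norm, and substituting literals or constants does not increase the degree. So we may assume that $f$ is computed by a skeleton. Take $R,R',U,T,p$ from Theorem~\ref{thm:walk}.

For a matrix $M$ whose entries are functions of $z$, put
\[
\nu(M)=\max_{e}\sum_{e'}\|\wh{M_{e'e}}\|_1 .
\]
Then $\nu(MM')\le\nu(M)\nu(M')$. A column of $R$ or $R'$ is either a constant unit vector with at most $26$ nonzero entries, or has the single nonzero entry $-z_e$. Hence $\nu(R),\nu(R')\le\sqrt{26}$, and $\nu(U^t)\le26^t$. The entries of $U$ have degree at most one. Therefore
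\[
\deg p\le T,\qquad\|\wh p\|_1\le26^T .
\]

It remains to reduce the error. The polynomial $q=1-2p^2$ takes values in $[-1,1]$, and satisfies $qf\ge7/18>1/3$ everywhere. For odd $k$, put $P=\mathsf{Maj}_k(q,\dots,q)$, where $\mathsf{Maj}_k$ is the multilinear polynomial of majority. Then $P(z)$ is the expected majority of $k$ independent signs with mean $q(z)$. Hoeffding's inequality gives $\|f-P\|_\infty\le2e^{-k/18}$. By Cauchy--Schwarz, $\mathsf{Maj}_k$ has spectral norm at most $2^{k/2}$. So
\[
\deg P\le2kT,\qquad\|\wh P\|_1\le2^{k/2}\bigl(1+2\cdot26^{2T}\bigr)^k .
\]
Taking $k=O(\log(1/\eps))$ completes the proof.
\end{proof}

The bound $\ent(\wh f^{\,2})=O(\sqrt L)$ now follows from \cite[Theorem~3.2]{PS26}. We give a direct argument, which also yields concentration and the dependence on the variance.

\begin{theorem}
\label{thm:entropy}
Let a nonconstant $f$ be computed by a formula of size $L$, whose leaves may be signed parities. Put $V=\Var(f)$. Then
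\[
\ent(\wh f^{\,2})=O\Bigl(\sqrt L\,V\log\frac2V\Bigr)=O(\sqrt{LV}).
\]
Moreover, for $0<\eps\le1/2$, all but $\eps$ of the Fourier weight of $f$ lies on $2^{O(\sqrt L\log(1/\eps))}$ coefficients.
\end{theorem}

\begin{proof}
For an integer $j\ge1$, let $P_j$ be the approximant of Theorem~\ref{thm:norm} with error $2^{-j}$. Put $\theta_j=4^{-j}2^{-Cj\sqrt L}$. Let $g$ be the part of the Fourier expansion of $f$ consisting of the coefficients with $|\wh f(S)|\le\theta_j$. Then
\[
\|g\|_2^2=\langle g,f-P_j\rangle+\langle g,P_j\rangle
\le2^{-j}\|g\|_2+\theta_j\|\wh{P_j}\|_1
\le2^{-j}\|g\|_2+4^{-j}.
\]
Hence $\|g\|_2^2\le3\cdot4^{-j}$. At most $\theta_j^{-2}$ coefficients exceed $\theta_j$ in absolute value. Taking $j=\lceil\log(1/\eps)\rceil+1$ proves the concentration statement.

Now draw $S$ with probability $\wh f(S)^2$, and put $X=\log(1/\wh f(S)^2)$. With $C'=2C+4$, we have shown that for all integers $j\ge0$,
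\[
\Pr\bigl[S\ne\emptyset,\ X\ge C'j\sqrt L\bigr]\le\min\{V,\,3\cdot4^{-j}\}.
\]
The nonempty sets therefore contribute at most
\[
C'\sqrt L\sum_{j\ge0}\min\{V,\,3\cdot4^{-j}\}=O\Bigl(\sqrt L\,V\log\frac2V\Bigr)
\]
to the entropy. The empty set contributes $(1-V)\log\frac1{1-V}\le2V$.
\end{proof}

These bounds are optimal in $L$. For $x,y\in\{0,1\}^m$, let $\IP_m(x,y)=(-1)^{\sum_ix_iy_i}$. Parity on $m$ inputs has formulas of size $O(m^2)$, and hence so does $\IP_m$. All $4^m$ Fourier coefficients of $\IP_m$ have magnitude $2^{-m}$. Its entropy is therefore $2m$, and half of its weight requires $4^m/2$ coefficients. Any $1/3$-approximant $P$ satisfies $2/3\le\langle P,\IP_m\rangle\le2^{-m}\|\wh P\|_1$.

\section{Application to Formula Lower Bounds}
\label{sec:lower}

We begin with bipartite formulas.

\begin{theorem}
\label{thm:bipartite}
The bipartite formula size of $\IP_m$ is $\Theta(m^2)$. More generally, for $0<\eps\le1/4$, a bipartite formula whose correlation with $\IP_m$ is at least $2\eps$ has size $\Omega(m^2/\log^2(1/\eps))$.
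\end{theorem}

\begin{proof}
The upper bound was noted above. Let $G$ be a bipartite formula of size $L$. Apply Theorem~\ref{thm:norm} to its skeleton, and substitute the leaf functions. Every monomial becomes a product $\alpha(x)\beta(y)$ of two sign-valued functions. The matrix of $\IP_m$ has operator norm $2^{m/2}$, so each such product has correlation at most $2^{-m/2}$ with $\IP_m$. Thus
\[
|\E[G\cdot\IP_m]|\le\eps+2^{C\sqrt L\log(1/\eps)}\,2^{-m/2}.
\]
If the left side is at least $2\eps$, then $(C\sqrt L+1)\log(1/\eps)\ge m/2$. Since $L\ge1$, the claim follows.
\end{proof}

Next we convert average-case hardness into worst-case size, with no logarithmic loss.

\begin{theorem}
\label{thm:tradeoff}
Let $s\ge r\ge1$, and let $g$ be Boolean. If $|\E[gG]|\le2^{-r}$ for every formula $G$ of size at most $s$, then $\size(g)=\Omega(rs)$.
\end{theorem}

\begin{proof}
Put $L=\size(g)$. The hypothesis implies $L>s$. By Theorem~\ref{thm:norm}, there is a constant $C_0$ such that every skeleton of size $t$ has a $1/3$-approximant of degree at most $C_0\sqrt t$ and spectral norm at most $2^{C_0\sqrt t}$. Put $\tau=r/(6C_0)$. If $\tau<1$, then $L>s$ already proves the claim. So assume $\tau\ge1$. We may take $C_0\ge1$, and then $r\ge6$.

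Apply Lemma~\ref{lem:contract}(i) with $m=\lceil6L/\tau^2\rceil$. It expresses $g$ as a skeleton of size at most $\tau^2$, applied to formulas $G_a$ of size at most $m$. Take a $1/3$-approximant of this skeleton, of degree at most $r/6$ and spectral norm at most $2^{r/6}$. Substitute $z_a=1-2\cdot\mathbf 1[G_a\text{ is true}]$ and expand. We obtain
\[
\Bigl\|g-\sum_Kc_K\mathbf 1_K\Bigr\|_\infty\le\frac13,
\qquad
\sum_K|c_K|\le3^{r/6}\,2^{r/6}\le2^{r/2},
\]
where each $K$ is a conjunction of at most $r/6$ of the $G_a$.

Suppose that $mr/6\le s$. Then each $K$ is a formula of size at most $s$. Its indicator is $(1-K)/2$, and constants are formulas of size one, so $|\E[g\mathbf 1_K]|\le2^{-r}$. This gives $2/3\le2^{r/2}2^{-r}\le1/8$, a contradiction. Hence $m>6s/r$, and so
\[
\frac{6L}{\tau^2}>\frac{6s}r-1\ge\frac{5s}r .
\]
Therefore $L=\Omega(\tau^2s/r)=\Omega(rs)$.
\end{proof}

Following Bogdanov \cite{Bog18}, we apply this to a small-bias generator, namely that of Alon, Goldreich, H\aa stad and Peralta \cite{AGHP92}. Identify $\mathbb F_{2^{2n}}$ with $\mathbb F_2^{2n}$ by a polynomial basis. For $a,b\in\mathbb F_{2^{2n}}$ and an $n$-bit integer $0\le x<2^n$, define
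\[
A_n(a,b,x)=(-1)^{\langle a^x,\,b\rangle},
\]
with $0^0=1$. This function has $5n$ input bits. It is computable in polynomial time, since the required irreducible polynomial can be found in deterministic polynomial time \cite{Sho90}.

\begin{theorem}
\label{thm:explicit}
$\size(A_n)=\Omega\bigl(n^3/(\log n\,\log\log n)\bigr)$.
\end{theorem}

\begin{proof}
Let $n$ be large, and choose $a,b$ uniformly. For a nonempty set $X$ of exponents, $\sum_{x\in X}a^x$ is a nonzero polynomial in $a$ of degree less than $2^n$. Hence
\begin{equation}
\label{eq:bias}
0\le\E_{a,b}\prod_{x\in X}A_n(a,b,x)=\Pr_a\Bigl[\sum_{x\in X}a^x=0\Bigr]\le2^{-n}.
\end{equation}

Fix a restriction $\rho$ of the bits of $x$ that leaves $k$ of them free, where $8\log n\le k\le32\log n$. Let $g=A_n(a,b,\cdot)|_\rho$. Fix a formula $G$ on the $k$ free bits, and let $\xi=\E_x[gG]$, which is a random variable depending on $a$ and $b$.

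Put $\ell=\lfloor n/k\rfloor$, and expand $\xi^{2\ell}$ as an average over $2\ell$ independent points of the subcube. The probability that every point occurs an even number of times is at most $(2\ell/2^k)^\ell$. Every other tuple contributes at most $2^{-n}$ in expectation, by \eqref{eq:bias}. Since $2\ell\le2^{k/4}$ and $k\ell\le n$,
\[
\E_{a,b}\,\xi^{2\ell}\le(2\ell/2^k)^\ell+2^{-n}\le2\cdot2^{-3k\ell/4}.
\]
Markov's inequality and $k\ell\ge n-k$ give
\[
\Pr_{a,b}\bigl[|\xi|>2^{-k/8}\bigr]\le2\cdot2^{-k\ell/2}\le2^{-n/3}.
\]

There are at most $(32(k+1))^s$ formulas of size at most $s$ on $k$ variables. This is at most $2^{n/4}$ for $s=\lfloor cn/\log\log n\rfloor$, where $c>0$ is a small constant. So with probability $1-o(1)$, the function $g$ has correlation at most $2^{-k/8}$ with all of them. Theorem~\ref{thm:tradeoff} then gives
\[
\size(g)=\Omega(ks)=\Omega(n\log n/\log\log n).
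\]

Finally, let $\rho$ be a $p$-random restriction with $p=16(\log n)/n$. The number of free bits lies in the range above with probability $1-o(1)$. Apply Theorem~\ref{thm:shrink} for each fixed pair $(a,b)$, and use $\size(A_n(a,b,\cdot))\le\size(A_n)$. We obtain
\[
\Omega\Bigl(\frac{n\log n}{\log\log n}\Bigr)\le\E_{a,b,\rho}\,\size(g)\le O\Bigl(\frac{\log^2n}{n^2}\,\size(A_n)+1\Bigr),
\]
which proves the theorem.
\end{proof}

\section{Application to Quantum Communication Complexity}
\label{sec:qcc}

Two parties can run a local walk while each holds a copy of its position. Only the position within the current block has to be sent. This is the idea behind the disjointness protocol of \cite{AA05}.

\begin{theorem}
\label{thm:qcc}
Let $M(x,y)$ be computed by a skeleton of size $L$ whose leaves have the form $z_e=\alpha_e(x)\beta_e(y)$, for arbitrary sign-valued functions $\alpha_e,\beta_e$. Then $M$ has a quantum protocol with error at most $1/3$ that communicates $O(\sqrt L)$ qubits and uses no prior entanglement.
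\end{theorem}

This covers all bipartite formulas, and all XOR functions $f(x\oplus y)$ with $\size(f)\le L$.

\begin{proof}
Use the notation of Theorem~\ref{thm:walk}. The parties represent a unit vector $w\in\mathbb R^\Omega$ by the state $\sum_ew_e|e\rangle|e\rangle$, with one register each. They start from $\delta_o$, which is a product state.

To apply $R$ or $R'$, each party reversibly rewrites $e$ as a pair, consisting of its block and its position in that block. The position takes five qubits, and Bob sends these to Alice. She erases this second copy using her own, and applies the matrix of the current block. She then copies the new position and returns it to Bob, and both undo the rewriting. On a block $(-z_e)$, Alice instead applies the phase $-\alpha_e(x)$ and Bob applies the phase $\beta_e(y)$. So one application of $U$ costs $20$ qubits.

Alice prepares a counter $t$ in uniform superposition over $\{0,\dots,T-1\}$, and sends Bob a copy of it. They run $T-1$ rounds. In round $i$ the block matrices and phases are applied only if $i\le t$. Bob then returns his copy of the counter, and Alice erases it. The state is now
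\[
\frac1{\sqrt T}\sum_{t<T}|t\rangle\sum_e(U^t)_{eo}\,|e\rangle|e\rangle .
\]
Alice accepts if her counter is in the uniform superposition and her register is $o$, and she sends the answer to Bob. She accepts with probability $p(z)^2$. This is at least $25/36$ on true inputs and at most $1/36$ on false inputs. The total communication is $20T+O(\log T)=O(\sqrt L)$.
\end{proof}

Theorem~\ref{thm:qcc} combines with the entropy lower bound of \cite[Theorem~5.1]{PS26}. For probability vectors $\mu$ and $\lambda$ on the rows and columns of a sign matrix $M$, let $H_{\mu,\lambda}(M)$ be the entropy of the squared singular values of the matrix $(\sqrt{\mu_x\lambda_y}\,M(x,y))_{x,y}$. That theorem states that bounded-error quantum protocols for $M$ need $\Omega(H_{\mu,\lambda}(M))$ qubits. Hence every bipartite formula for $M$ has size
\[
\Omega\Bigl(\max_{\mu,\lambda}H_{\mu,\lambda}(M)^2\Bigr).
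\]
For $\IP_m$ with uniform weights the entropy is $m$. So this lower bound and Theorem~\ref{thm:qcc} are both tight.

\end{document}
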